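\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Lm}{{\Omega^*}}
\newcommand{\bom}{\overline\Omega}
\newcommand{\blm}{\overline{\Omega^*}}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\m}{\mathfrak m}
\newcommand{\cc}{\mathsf c}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal regularity of free boundaries]{Optimal regularity of free boundaries in optimal transportation}
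\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal regularity of the free boundary in optimal partial transport with the quadratic cost between two bounded convex domains. The domains need not be smooth, strictly convex or far apart. Away from their common region, the free boundary is locally $C^{1,1}$ if the densities are Dini continuous, and it is $C^{1,\beta}$ up to the fixed boundary, for every $\beta<1$, if they are continuous. It is $C^{2,\alpha}$ if the densities are $C^\alpha$ and the target is $C^{1,\alpha}$. Examples show that the $C^{1,1}$ regularity cannot be improved to $C^2$, does not extend to the fixed boundary, and fails for continuous densities.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om,\Lm\subset\R^n$, $n\ge2$, be bounded convex domains carrying densities $f,g$ which lie between two positive constants. We extend $f,g$ by zero and fix a mass $m$ with
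\begin{equation}\label{mass}
\int\min\{f,g\}<m\le\min\Big\{\int f,\ \int g\Big\}.
\end{equation}
The optimal partial transport problem is to minimise
\[
\int\cc(x,y)\,d\gamma(x,y),\qquad \cc(x,y)=\tfrac12|x-y|^2,
\]
over nonnegative measures $\gamma$ of total mass $m$ whose marginals $f_m,g_m$ satisfy $f_m\le f$ and $g_m\le g$.

The minimiser is unique and is induced by a map $T$. This is due to Caffarelli and McCann \cite{CM} for disjoint domains and to Figalli \cite{F1} in general. By duality \cite[\S2]{CM}, there are a constant $\lambda$ and continuous functions $a\ge0$ on $\bom$ and $a^*\ge0$ on $\blm$ such that
\begin{equation}\label{dual}
\begin{gathered}
a(x)+a^*(y)\ge\lambda-\cc(x,y),\quad\text{with equality on }\operatorname{spt}\gamma,\\
f_m=f\ \text{ on }U:=\Om\cap\{a>0\},\qquad g_m=g\ \text{ on }V:=\Lm\cap\{a^*>0\}.
\end{gathered}
\end{equation}
Conversely, an admissible plan satisfying \eqref{dual} is optimal. We call $U$ and $V$ the active regions, and
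\[
\F:=(\p U\cap\Om)\setminus\blm
\]
the \emph{free boundary}. If $\bom\cap\blm=\emptyset$, this is all of $\p U\cap\Om$. If the domains overlap, we stay away from the common region, as in \cite{F1,I,CLW2}. All our statements have counterparts with source and target exchanged.

For strictly convex domains separated by a hyperplane, Caffarelli and McCann \cite{CM} proved that $\F$ is $C^{1,\delta}$ in the interior of $\Om$ for some $\delta>0$. Figalli \cite{F1} and Indrei \cite{I} treated overlapping domains, and Chen and Liu \cite{CL} removed the strict convexity. At the fixed boundary $\p\Om$, the H\"older estimates of \cite{CM,I} hold outside an exceptional set. This set contains the \emph{nontransverse} points, where $T(x)-x$ is an outer normal of $\Om$, and its size was estimated in \cite{I} under stronger assumptions on the domains. Our first result shows that there are no exceptional points.

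\begin{theorem}\label{thm1}
Let $\Om,\Lm$ be bounded convex domains, let $f,g$ be bounded away from zero and infinity, and let $m$ satisfy \eqref{mass}. Then $T$ is injective and locally H\"older continuous on $\overline U\setminus\blm$. Near each point of $\overline\F\setminus\blm$, the set $\overline\F$ lies in a $C^{1,\delta}$ hypersurface, for some $\delta>0$, with unit normal
\[
\nu(x)=\frac{T(x)-x}{|T(x)-x|}.
\]
If such a point $x$ lies on $\p\Om$, then $\nu(x)$ is not an outer normal of $\Om$ at $x$.
\end{theorem}

Higher regularity was left open in \cite{CM}. For $C^\alpha$ densities, Chen and Liu \cite{CL} proved that $\F$ is $C^{2,\alpha}$ when the domains are $C^{1,1}$ and sufficiently far apart. Chen, Liu and Wang \cite{CLW2} removed the condition on the distance for uniformly convex $C^2$ domains. For polyhedral targets, not necessarily convex, $\F$ is smooth outside a closed set of dimension at most $n-2$; see \cite{CLL,CLLLW}.

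For the complete transport between arbitrary convex domains, the potential is $C^{1,\beta}$ up to the boundary for every $\beta<1$, by the work of Savin and Yu \cite{SY}, Collins and Tong \cite{CT}, and Chen, Li and Wang \cite{CLiW}. In general it is not $C^{1,1}$. By Collins, Firester and Tong \cite{CFT}, this already happens when a smooth boundary point is mapped to a vertex. Our main result is that the free boundary is nevertheless $C^{1,1}$, and thus more regular than the potential which defines it.

\begin{theorem}\label{thm2}
Assume the hypotheses of Theorem \ref{thm1}.

\noindent $i)$ If $f\in C^0(\bom)$ and $g\in C^0(\blm)$, then $T$ is locally $C^\beta$ on $\overline U\setminus\blm$ for every $\beta\in(0,1)$. In particular, $\F$ is $C^{1,\beta}$ up to $\p\Om\setminus\blm$.

\noindent $ii)$ If $f,g$ are Dini continuous, then $\F$ is locally $C^{1,1}$.

\noindent $iii)$ If $f,g\in C^\alpha$ and $\p\Lm\in C^{1,\alpha}$ for some $\alpha\in(0,1)$, then $\F$ is locally $C^{2,\alpha}$. If $f,g$ and $\p\Lm$ are $C^\infty$, then $\F$ is $C^\infty$.
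\end{theorem}

Here Dini continuity means that $f,g$ have a modulus of continuity $\omega$ with $\int_0^1\omega(r)\,dr/r<\infty$. Parts $i)$ and $ii)$ are optimal.

\begin{theorem}\label{thm3}
Let $n=2$ and $\bom\cap\blm=\emptyset$.

\noindent $i)$ If $f=g=1$, $m<|\Om|$, and the corners of $\Lm$ are dense in $\p\Lm$, then $\F$ is nonempty and no arc of $\F$ is $C^2$.

\noindent $ii)$ If $f=g=1$, the domains are discs, and $m=|\Lm|<|\Om|$, then $\F$ is not $C^{1,1}$ up to $\p\Om$.

\noindent $iii)$ There are rectangles $\Om,\Lm$, a positive $g\in C^0(\blm)$ and a mass $m$ such that, with $f=1$, the free boundary is not locally $C^{1,1}$.
\end{theorem}

Taking the product of both domains with a cube gives such examples in every dimension.

\begin{remark}
We use the monotonicity formula of Collins and Tong \cite{CT}, in a Gaussian form adapted to the non-convex sets $U$ and $V$. The idea of treating continuous densities by averaging over scales is from \cite{CLiW}; a localised formula appears in \cite{CLLLW}. It is also remarked in \cite{CLiW} that the methods there give interior $C^{1,\beta}$ and $C^{2,\alpha}$ regularity for the related problem with two convex targets. So part $iii)$ and the interior case of part $i)$ of Theorem \ref{thm2} were to be expected. The main new results are part $ii)$, the regularity up to $\p\Om$, and their sharpness.

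Part $ii)$ rests on a second almost monotone quantity, which measures the tangential size of the sub-level sets. Its derivative is estimated by the Brascamp--Lieb inequality, with an error that is linear in the defect of the first formula and hence summable over all scales. The Brascamp--Lieb inequality was used in \cite{CFT} to prove a splitting theorem for homogeneous transport maps.
\end{remark}

The paper is organised as follows. Section \ref{S2} fixes the notation. Theorem \ref{thm1} is proved in \S\ref{S3}, Theorem \ref{thm2} in \S\ref{S4}, and Theorem \ref{thm3} in \S\ref{S5}.

\section{Preliminaries and notations}\label{S2}

We write $c,C$ for positive constants, and $s\approx s'$ if $cs\le s'\le Cs$. Let
\[
\Gamma=\{(x,y)\in\bom\times\blm:\ a(x)+a^*(y)=\lambda-\cc(x,y)\},
\]
with slices $\Gamma(x)$ and $\Gamma^{-1}(y)$. For $x\in\bom$, $y\in\blm$ and $z\in\R^n$, put
\[
P_y(z)=\lambda-a^*(y)-\cc(z,y),\quad P^*_x(z)=\lambda-a(x)-\cc(x,z),\quad A=\max_{y\in\blm}P_y,\quad A^*=\max_{x\in\bom}P_x^*.
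\]
By \eqref{dual}, $a=\max\{A,0\}$ on $\bom$, and $\Gamma(x)\neq\emptyset$ if and only if $A(x)\ge0$. In particular $\Om\cap\{P_y>0\}\subset U$, which is the interior ball condition of \cite{CM}. The same holds on the target side. The functions
\[
u_y=A-P_y,\qquad v_x=A^*-P^*_x
\]
are nonnegative and convex on $\R^n$. For $(x,y),(x',y')\in\Gamma$ we have $u_y(x)=v_x(y)=0$, and a direct computation gives
\begin{gather}
u_y(x')=v_{x'}(y),\qquad u_y(x')+v_x(y')=(x'-x)\cdot(y'-y),\label{id1}\\
v_{x'}(z)=v_{x'}(y)+v_x(z)-(x'-x)\cdot(z-y)\qquad\forall\,z\in\R^n.\label{id2}
\end{gather}

Call $(x,y)\in\Gamma$ \emph{regular} if $x\ne y$ or $a(x)a^*(y)>0$. The regular pairs form an open subset of $\Gamma$, which contains every pair with $x\notin\blm$. Let $N=\bom\cap\{a=0\}$. If $(x,y)$ is regular, then $y\notin N$. Indeed, if $y\in\bom$ then $a(y)\ge\lambda-a^*(y)=a(x)+\cc(x,y)>0$.

Up to an affine function, $v_x$ is the Legendre transform of the convex function $\frac12|\cdot|^2+a$ on $\bom$. The gradient of the latter function pushes $f$ forward to $g_m+(f-f_m)$, because $Da=0$ a.e.\ on $N$. Hence the Monge--Amp\`ere measure $\mu$ of $v_x$, which does not depend on $x$, satisfies
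\begin{equation}\label{MA}
c\,|E\cap V|\le\mu(E)\le C\,|E\cap\Lm\cap\{A^*\ge0\}|\qquad\text{for Borel sets }E\subset\R^n\setminus N.
\end{equation}
If $A(x)\ge0$, then $\Gamma(x)$ is the subdifferential of $\frac12|\cdot|^2+A$ at $x$, so it is compact and convex. Let $\mathcal N(x)$ be the cone of outer normals of $\Om$ at $x$, with $\mathcal N(x)=\{0\}$ for $x\in\Om$. By the rules for the subdifferential of a sum and of a maximum,
\begin{equation}\label{K}
K(x):=\{v_x=0\}=\begin{cases}\Gamma(x)+\mathcal N(x)&\text{if }A(x)>0,\\ \operatorname{conv}(\Gamma(x)\cup\{x\})+\mathcal N(x)&\text{if }A(x)=0.\end{cases}
\end{equation}

We recall three standard tools.

\emph{Centred sections} (\cite{C92}, \cite[Appendix A]{CM}, \cite{Fb}). Let $w\ge0$ be a convex function on $\R^n$ whose graph contains no line, and let $h>w(y)$. There is an affine function $L$ with $L(y)=w(y)+h$ such that $Z=\{w<L\}$ is bounded and has barycentre $y$. Write $sZ$ for dilations about $y$. Then $-\frac1nZ\subset\overline Z$, and so $0\le w\le L\le2(n+1)h$ in $Z$. The Monge--Amp\`ere measure $\mu$ of $w$ satisfies Alexandrov's estimates
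\begin{equation}\label{Alex}
\mu(\tfrac12Z)|Z|\le Ch^n,\qquad (L-w)^n\le Cs\,\mu(Z)|Z|\ \text{ in }Z\setminus(1-s)Z,\quad 0<s<1.
\end{equation}

\emph{Interior regularity.} A strictly convex Alexandrov solution of the Monge--Amp\`ere equation with positive right-hand side is locally $W^{2,p}$ for all $p<\infty$ if the right-hand side is continuous \cite{C90}. It is locally $C^2$ if the right-hand side is Dini continuous \cite{JW}, and locally $C^{2,\alpha}$ if it is $C^\alpha$ \cite{C90}.

\emph{The Brascamp--Lieb inequality} (\cite{BL}; see \cite{BoL} for convex domains). Let $W$ be a bounded open convex set, and let $\Phi\in C^2(W)$ be bounded with $D^2\Phi>0$. If $\phi\in C^1(W)$ is bounded and $\bar\phi$ is its mean with respect to $e^{-\Phi}dy$, then
\begin{equation}\label{BL}
\int_W(\phi-\bar\phi)^2e^{-\Phi}\,dy\le\int_W(D^2\Phi)^{-1}D\phi\cdot D\phi\ e^{-\Phi}\,dy.
\end{equation}

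\section{$C^1$ and $C^{1,\delta}$ regularities}\label{S3}

We first exclude nontransverse points.

\begin{lemma}\label{trans}
If $(x_0,y_0)$ is regular, then $P_{y_0}>0$ somewhere in $\Om$ and $P^*_{x_0}>0$ somewhere in $\Lm$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the first assertion. Suppose $P_{y_0}\le0$ in $\Om$. Since $P_{y_0}(x_0)=a(x_0)\ge0$, we have $a(x_0)=0$, and $x_0$ is the point of $\bom$ nearest to $y_0$. Also $x_0\neq y_0$, as the pair is regular.

If $P^*_{x_0}\le0$ in $\Lm$ as well, then $a^*(y_0)=0$ and $y_0$ is the point of $\blm$ nearest to $x_0$. Thus $|x_0-y_0|=\operatorname{dist}(\Om,\Lm)$ and $\lambda=\cc(x_0,y_0)$. This forces $A<0$ in $\Om$, contrary to $m>0$.

So $\Lm\cap\{P^*_{x_0}>0\}$ is a nonempty open convex subset of $V$. Its closure contains $y_0$, because $P^*_{x_0}$ is concave and $P^*_{x_0}(y_0)\ge0$. Hence $g_m(B_r(y_0))\ge cr^n$ for small $r$. Now let $(x,y)\in\Gamma$ with $|y-y_0|<r$. Since $a(x_0)=0\le a(x)$, \eqref{dual} gives $|x-y|\le|x_0-y|$, and so
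\[
|x-x_0|^2\le2(x-x_0)\cdot(y_0-x_0)+2r|x-x_0|.
\]
The first term on the right is nonpositive. Therefore $|x-x_0|\le2r$ and $|(x-x_0)\cdot(y_0-x_0)|\le2r^2$. These points $x$ fill a set of measure $O(r^{n+1})$. Thus $g_m(B_r(y_0))\le Cr^{n+1}$, a contradiction.
\end{proof}

The next lemma follows Caffarelli's method \cite{C92}. Although $V$ is not convex, Lemma \ref{trans} makes $\mu$ doubling on centred sections.

\begin{lemma}\label{ext}
Let $(\bar x,\bar y)$ be regular, and suppose that $\bar y$ is an extreme point of $K(\bar x)$. There are $\sigma,C>0$ such that, for all $(x,y),(x',y')\in\Gamma$ close to $(\bar x,\bar y)$,
\[
v_x\big(y'+\sigma(y'-y)\big)\le Cv_x(y').
\]
\end{lemma}

\begin{proof}
Assume $y\ne y'$. Put $y_s=y+s(y'-y)$, $\theta=1/(4n)$ and $\hat y=y_{1-\theta}$. Let $M\ge2$ be a large constant, and let $h>Mv_x(y')$ be small. By convexity $v_x\le h/M$ on $[y,y']$. Let $Z=\{v_x<L\}$ be the section of height $h$ centred at $\hat y$.

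\emph{Step 1.} If the pairs are close to $(\bar x,\bar y)$ and $h$ is small, then $Z\cap N=\emptyset$. Otherwise, using $-\frac1nZ\subset\overline Z$ and $v_x\le Ch$ in $Z$, we obtain in the limit a point $z\in N$ such that $z$ and $\bar y-(z-\bar y)/n$ both lie in $K(\bar x)$. Since $\bar y\notin N$, this contradicts the extremality of $\bar y$.

\emph{Step 2.} We claim that $\mu(Z)\le C\mu(\frac12Z)$. By Lemma \ref{trans} and continuity, there is a fixed $z^*\in\Lm$ with $P^*_x(z^*)\ge c$. Also $P_x^*(y)\ge0$ and $P^*_x(y')\ge-h/M$, so $P^*_x(\hat y)\ge-h/M$. The slopes of $v_x$ and $L$ lie in $\bom-x$, so $Z$ contains the ball of radius $h/\operatorname{diam}\Om$ about $\hat y$. Hence, if $M$ is large, the segment $[\hat y,z^*]$ contains a point $z_1\in Z\cap\Lm$ with $P_x^*(z_1)\ge c'h$, where $c'\geq4/M$ is independent of $M$.

On $Z\cap\Lm\cap\{A^*\ge0\}$ we have $P^*_x=A^*-v_x\ge-2(n+1)h$. By concavity of $P^*_x$, for a small fixed $\kappa>0$ the homothety
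\[
z\mapsto\tfrac12\hat y+\tfrac12\big((1-\kappa)z_1+\kappa z\big)
\]
maps this set into $\frac12Z\cap\Lm\cap\{P_x^*>0\}\subset\frac12Z\cap V$. The claim follows from \eqref{MA}. By \eqref{Alex}, there is therefore a constant $s_0\in(0,1)$ such that
\begin{equation}\label{edge}
L-v_x<h/2\quad\text{in }Z\setminus(1-s_0)Z.
\end{equation}

\emph{Step 3.} Let $\{s:y_s\in Z\}=(1-\theta-l',\,1-\theta+l)$, so that $l'\le nl$. We claim that $y_{1+s_0\theta}\in\overline Z$. This is clear if $l\ge2\theta$. If $l<2\theta$, the left end point lies on $[y,y']$, and there $L=v_x\le h/2$. Since $L(\hat y)\ge h$, the function $L(y_s)$ increases with $s$, and $(L-v_x)(y')\ge h/2$. By \eqref{edge}, $\theta\le(1-s_0)l$, and the claim follows.

Thus $v_x(y_{1+s_0\theta})\le2(n+1)h$. Let $h$ decrease to $Mv_x(y')$.
\end{proof}

\begin{corollary}\label{inj}
If $(\bar x,\bar y)$ is regular, then $\Gamma(\bar x)=\{\bar y\}$, $\Gamma^{-1}(\bar y)=\{\bar x\}$, and $\bar y$ is an extreme point of $K(\bar x)$.
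\end{corollary}

\begin{proof}
By \eqref{K}, $K(\bar x)$ contains no line. So it is the convex hull of its extreme points plus $\mathcal N(\bar x)$ \cite[Theorem 18.5]{R}. We show that some extreme point $y_1$ makes $(\bar x,y_1)$ a regular pair.

If $A(\bar x)>0$, any extreme point will do. Indeed it lies in $\Gamma(\bar x)$, and if it equals $\bar x$, then $a^*(\bar x)=\lambda-a(\bar x)=a^*(\bar y)+\cc(\bar x,\bar y)>0$. If $A(\bar x)=0$, there is an extreme point $y_1\ne\bar x$, and it lies in $\Gamma(\bar x)$. For otherwise $K(\bar x)=\bar x+\mathcal N(\bar x)$, so $\bar y-\bar x\in\mathcal N(\bar x)$ and $P_{\bar y}\le0$ in $\Om$, contrary to Lemma \ref{trans}.

If the convex set $\Gamma(\bar x)$ contained a point $y_2\ne y_1$, we could take $y_2$ close to $y_1$. Lemma \ref{ext}, applied to $(\bar x,y_2)$ and $(\bar x,y_1)$, would give $y_1+\sigma(y_1-y_2)\in K(\bar x)$, which is impossible. Hence $\Gamma(\bar x)=\{y_1\}=\{\bar y\}$. By symmetry $\Gamma^{-1}(\bar y)=\{\bar x\}$.
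\end{proof}

We now fix the local setting for the rest of the paper. Let $(\bar x,\bar y)$ be regular, let $r_0$ be small, and put
\[
\Gamma_0=\{(x,y)\in\Gamma:\ |y-\bar y|<r_0\}.
\]
Since $\Gamma$ is compact, Corollary \ref{inj} shows that $\Gamma_0$ is a small neighbourhood of $(\bar x,\bar y)$ in $\Gamma$. It is the graph of a homeomorphism $T$ between relatively open subsets of $\bom\cap\{A\ge0\}$ and $\blm\cap\{A^*\ge0\}$, and $DA(x)=T(x)-x$.

By Lemma \ref{trans}, there is a closed ball $\mathcal B\subset\Om$ on which $P_y\ge c$ for all $(x,y)\in\Gamma_0$. Let $\xi_0$ be the vector from $\bar x$ to the centre of $\mathcal B$. If $A(\bar x)=0$, then $DA(\bar x)\cdot\xi_0>0$ by the concavity of $P_{\bar y}$. So near $\bar x$, each of $\Om$ and $\{A>0\}$ is either a full neighbourhood or a Lipschitz epigraph in the direction $\xi_0$. Consequently, near $\bar x$, the set $U$ is Lipschitz, $\overline U=\bom\cap\{A\ge0\}$, $f_m=f\chi_U$, and the outer normal $\nn$ of $U$ satisfies
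\begin{equation}\label{cone}
\nn\cdot\xi_0\le-c\quad\text{a.e.\ on }\p U.
\end{equation}
The same holds for $V$ near $\bar y$. By invariance of domain, $T$ maps interior points to interior points and boundary points to boundary points.

A \emph{base point} is a pair $(x_0,y_0)\in\Gamma$ with $|y_0-\bar y|<r_0/2$. Constants will not depend on the base point. For $(x,y)\in\Gamma_0$ we write
\[
X=x-x_0,\quad Y=y-y_0,\quad u=u(X)=u_{y_0}(x),\quad v=v(Y)=v_{x_0}(y),\quad \psi=X\cdot Y.
\]
Then $Y=Du$, $X=Dv$, and $\psi=u+v$ by \eqref{id1}. In the interior, $u$ is a strictly convex Alexandrov solution of $\det D^2u=f/g\circ T$, and similarly for $v$.

\begin{lemma}\label{geo}
There are $c_1,\delta\in(0,\frac12]$ such that, for any points $(X,Y)$ and $(\tilde X,\tilde Y)$ of $\Gamma_0$,
\begin{equation}\label{abc}
u,v\ge c_1\psi,\qquad|\tilde X\cdot Y|\le C(\psi+\tilde\psi),\qquad|X|+|Y|\le C\psi^\delta.
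\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{ext} and convexity, $\sigma\psi\le v((1+\sigma)Y)\le Cv(Y)$. Exchanging the two pairs and using \eqref{id1}, we get $\sigma\psi\le Cu(X)$.

By \eqref{id2}, $\tilde X\cdot z\le u(\tilde X)+v(z)$ for all $z\in\R^n$. Take $z=Y$ and $z=-\sigma Y$. By \eqref{id2} and Lemma \ref{ext},
\[
v(-\sigma Y)\le v_x\big(y_0+\sigma(y_0-y)\big)\le Cv_x(y_0)\le C\psi.
\]
This proves the second inequality.

For $z\in\mathcal B$ and small $s>0$, the point $\tilde X=s(z-x_0)$ corresponds to a point of $U$. Along this ray, $s\,\p_su=\tilde\psi\ge(1+c_1)u$. Hence $\tilde\psi\le Cs^{1+c_1}$. As $z$ ranges over a ball, the second inequality gives
\begin{equation}\label{ray}
s|Y|\le C\Big(\psi+\sup_{z\in\mathcal B}u\big(s(z-x_0)\big)\Big)\le C(\psi+s^{1+c_1}).
\end{equation}
Choosing $s\approx\psi^{1/(1+c_1)}$ bounds $|Y|$. The bound for $|X|$ is symmetric.
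\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Every $\bar x\in\overline U\setminus\blm$ belongs to a regular pair, so $T$ is injective on this set by Corollary \ref{inj}. By \eqref{abc}, $|Y|\le C(|X||Y|)^\delta$, and so $|Y|\le C|X|^\delta$. Moreover,
\[
|A(x)-A(x_0)-DA(x_0)\cdot X|=\big|u-\tfrac12|X|^2\big|\le C|X|^{1+\delta}.
\]
By Whitney's theorem, the restriction of $(A,DA)$ to $\overline U$ extends locally to a $C^{1,\delta}$ function and its gradient. Since $A=0$ and $DA=T(x)-x\neq0$ on $\overline\F\setminus\blm$, the implicit function theorem gives the hypersurface. The last assertion is Lemma \ref{trans}.
\end{proof}

\section{Higher order regularities}\label{S4}

In this section $f,g$ are continuous, with modulus of continuity $\omega$. We keep the local setting of \S\ref{S3}. In \S\ref{s41} we prove the monotonicity formula. The three parts of Theorem \ref{thm2} are proved in \S\ref{s42}, \S\ref{s43} and \S\ref{s44}.

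\subsection{The monotonicity formula}\label{s41}

For $t>0$ and a unit vector $e$, put
\[
S_t=\Gamma_0\cap\{\psi<t\},\qquad\m(t)=\gamma(S_t),\qquad\rho_e(t)=\sup_{S_t}|Y\cdot e|.
\]

\begin{lemma}\label{sec}
For $0<t\le1$ and $s\ge1$,
\begin{gather*}
ct^n\le\m(t)\le Ct^{n/2},\qquad\m(st)\le Cs^n\m(t),\qquad ct\le\rho_e(t),\qquad\rho_e(st)\le Cs\rho_e(t),\\
\int_{S_t}(Y\cdot e)^2d\gamma\ge c\rho_e(t)^2\m(t).
\end{gather*}
\end{lemma}

\begin{proof}
Identify $S_t$ with its projection to the target. It contains the convex set
\[
\W_t=\{y\in\Lm\cap B_{r_0}(\bar y):\ v<c_1t,\ P^*_{x_0}(y)>0\}\subset V,
\]
whose closure contains $y_0$. Fix $z^*\in\Lm$ with $P^*_{x_0}(z^*)\ge c$, and let $z_t=y_0+\kappa t(z^*-y_0)$ with $\kappa$ small. Then $v\le c_1t/2$ and $P^*_{x_0}\ge ct$ at $z_t$, while $v<t$ and $P^*_{x_0}\ge-t$ on $S_t$. So a homothety with centre $z_t$ and a fixed small ratio maps $S_t$ into $\W_t$. Hence $\m(t)\approx|\W_t|$ and $\rho_e(t)\approx\sup_{\W_t}|Y\cdot e|$.

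By convexity $\W_{st}-y_0\subset s(\W_t-y_0)$, and $\W_1$ contains a ball of fixed radius. Also, the mean of the square of an affine function over a convex body is comparable to its supremum. This proves everything except the upper bound for $\m$.

Let $\mathcal K$ and $\mathcal K'$ be the convex hulls of the points $\pm X$ and $\pm Y$ of $S_t$. By \eqref{abc}, $\mathcal K'$ lies in $Ct$ times the polar body of $\mathcal K$. By John's lemma, $\m(t)^2\le C|\mathcal K||\mathcal K'|\le Ct^n$.
\end{proof}

From now on $0<t\le t_1$, with $t_1$ small. Unmarked integrals are taken over $\Gamma_0$ with respect to $\gamma$. Integrals over $U,V,\p U,\p V$ are taken over the corresponding parts of the projections of $\Gamma_0$. By Lemma \ref{sec}, for fixed $\kappa>0$ and $k\ge0$,
\begin{equation}\label{poly}
\int(1+\psi/t)^ke^{-\kappa\psi/t}\approx\m(t),\qquad|Y\cdot e|\le C\rho_e(t)(1+\psi/t).
\end{equation}
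Let $H=D^2u$. By interior regularity, $Du$ and $Dv$ are locally in $W^{1,p}$, and $D^2v=H^{-1}$ a.e. Both Hessians are integrable up to the boundary, since $u,v$ are convex on $\R^n$. Define
\[
p=HX\cdot X,\qquad q=H^{-1}Y\cdot Y,\qquad E=p+q-2\psi=|H^{1/2}X-H^{-1/2}Y|^2,
\]
and
\[
G=e^{-\psi/t},\qquad\eps(t)=\omega(Ct^{\delta/2})+t^{\delta/2}.
\]

We shall apply the divergence theorem on the Lipschitz sets $U$ and $V$ to continuous $W^{1,1}$ vector fields, after multiplying them by a fixed cut-off function equal to $1$ near the base point. We shall also replace $f(x_0)\,dx$ and $g(y_0)\,dy$ by $d\gamma$. All integrands will be bounded by $Ct^{-k}(1+|H|+|H^{-1}|)e^{-c\psi/t}$. So the region $\{\psi\ge\sqrt t\}$, outside which the cut-off equals $1$, contributes $O(e^{-c/\sqrt t})$. By the lower bounds in Lemma \ref{sec}, this is absorbed in the error terms below, and we omit it. In the region $\{\psi<\sqrt t\}$, the change of measure multiplies the integrand by $1+O(\eps(t))$, by \eqref{abc}.

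Let $j=X\cdot\nn$ on $\p U$, and define $j_*$ on $\p V$ in the same way. The next lemma says that the non-convexity of $U$ is harmless.

\begin{lemma}\label{bdry}
We have $j^-\le C\psi$ on $\p U$. For fixed $\kappa>0$,
\[
\int_{\p U}e^{-\kappa\psi/t}\le Ct^{-1}\max_e\rho_e(t)\,\m(t)\le Ct^{\delta-1}\m(t).
\]
Likewise, $j_*^-\le C\psi$ on $\p V$ and $\int_{\p V}e^{-\kappa\psi/t}\le Ct^{\delta-1}\m(t)$.
\end{lemma}

\begin{proof}
On $\p\Om$ we have $j\ge0$ by convexity. At the other points of $\p U$ we have $A=0$, $\nn=-DA/|DA|$ and $|DA|=|y-x|\ge c$. There $P_{y_0}(x)\le0\le P_{y_0}(x_0)$, so by concavity
\[
X\cdot DA(x)=\psi+X\cdot DP_{y_0}(x)\le\psi+P_{y_0}(x)-P_{y_0}(x_0)\le\psi.
\]
Next, by \eqref{cone},
\[
c\int_{\p U}e^{-\kappa u/t}\le-\int_{\p U}e^{-\kappa u/t}\,\nn\cdot\xi_0=\frac\kappa t\int_U(Y\cdot\xi_0)e^{-\kappa u/t}\,dx.
\]
Now use \eqref{abc} and \eqref{poly}. The argument for $V$ is symmetric.
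\end{proof}

Define the \emph{defect}
\[
\D(t)=\frac1{\m(t)}\Big(\frac1t\int EG+\int_{\p U}j^+G+\int_{\p V}j_*^+G\Big),
\]
and put $\mathcal E(t)=\int_t^{t_1}\eps(s)\,ds/s$. Then $\mathcal E(t)=o(|\log t|)$ as $t\to0$, and $\mathcal E$ is bounded if $f,g$ are Dini continuous. The following is our version of \cite[Theorem 3.1]{CT}.

\begin{proposition}\label{mono}
We have
\begin{equation}\label{pq}
\frac1t\int(p+q)G\le C\m(t),\qquad\D(t)\le C,
\end{equation}
and
\begin{equation}\label{sum}
\big|\log\big(t^{-n/2}\m(t)\big)\big|+\int_t^{t_1}\D(s)\frac{ds}s\le C+C\mathcal E(t).
\end{equation}
\end{proposition}

\begin{proof}
Since $X\cdot D_x\psi=\psi+p$ and $Y\cdot D_y\psi=\psi+q$, the divergence theorem gives
\[
\int_U\Big(n-\frac{\psi+p}t\Big)G\,dx=\int_{\p U}jG,\qquad\int_V\Big(n-\frac{\psi+q}t\Big)G\,dy=\int_{\p V}j_*G.
\]
By Lemma \ref{bdry}, $j^-$ and $j_*^-$ contribute $O(t^\delta\m(t))$. This proves \eqref{pq}. Let $I_0(t)=\int G\approx\m(t)$, so that $tI_0'=t^{-1}\int\psi G$. Multiply the two identities by $f(x_0)$ and $g(y_0)$, pass to $d\gamma$, and add:
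\[
2nI_0-4tI_0'=\frac1t\int EG+f(x_0)\int_{\p U}j^+G+g(y_0)\int_{\p V}j_*^+G+O(\eps\m).
\]
Hence
\[
t\frac d{dt}\log\big(t^{-n/2}I_0\big)\le-c\D(t)+C\eps(t).
\]
By Lemma \ref{sec}, $t^{-n/2}I_0(t)\le C$ and $I_0(t_1)\ge c$. Integration gives \eqref{sum}.
\end{proof}

\subsection{$C^{1,\beta}$ regularity}\label{s42}

Fix a unit vector $e$, and let $\phi=Y\cdot e$ and $I_e(t)=\int\phi^2G$. By Lemma \ref{sec}, $I_e\approx\rho_e^2\m$. Apply the divergence theorem on $V$ to $\phi^2G\,Y$. By \eqref{poly}, \eqref{pq} and Lemma \ref{bdry},
\begin{equation}\label{yside}
\int\Big(n+2-\frac{\psi+q}t\Big)\phi^2G=g(y_0)\int_{\p V}\phi^2j_*^+G+O(\eps I_e).
\end{equation}
We have $|q-\psi|=|Y\cdot(H^{-1}Y-X)|\le\sqrt{qE}$ and $\phi^2G\le C\rho_e(t)^2e^{-\psi/(2t)}$. So \eqref{yside}, \eqref{pq} and the Cauchy--Schwarz inequality yield
\[
\Big|t\frac d{dt}\log\big(t^{-n/2-1}I_e\big)\Big|\le C\sqrt{\D(2t)}+C\eps(t).
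\]
Integrate this in $dt/t$, and use Cauchy--Schwarz and \eqref{sum}. We find that $\log(t^{-n/2-1}I_e)$ and $\log(t^{-n/2}\m)$ are both $o(|\log t|)$, uniformly in $e$ and in the base point. Therefore, for every $\eta>0$,
\begin{equation}\label{width}
c_\eta t^{\frac12+\eta}\le\rho_e(t)\le C_\eta t^{\frac12-\eta}.
\end{equation}
The same argument applies to the source, so $|X|+|Y|\le C_\eta\psi^{\frac12-\eta}$. Since $\psi\le|X||Y|$, we obtain for every $\eta>0$
\begin{equation}\label{Heta}
c_\eta|X|^{2+\eta}\le u\le C_\eta|X|^{2-\eta},\qquad|Y|\le C_\eta|X|^{1-\eta}.
\end{equation}
As in the proof of Theorem \ref{thm1}, this proves Theorem \ref{thm2} $i)$.\qed

\subsection{$C^{1,1}$ regularity}\label{s43}

Now let $\bar x\in\F$, so that $\bar y\in\p V$. The first assertion of the next lemma is the fact, due to \cite{CM}, that free boundary does not map to free boundary.

\begin{lemma}\label{obl}
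We have $a^*(\bar y)>0$, and so $V$ coincides with $\Lm$ near $\bar y$. Moreover, $\nu(\bar x)\cdot e^*>0$ for every inner unit normal $e^*$ of $\Lm$ at $\bar y$.
\end{lemma}

\begin{proof}
Suppose $a^*(\bar y)=0$. For small $s>0$, the point $x=\bar x+s(\bar y-\bar x)$ lies in $U$. Let $y=T(x)$. By \eqref{dual}, $|y-x|\le|\bar y-x|$. By monotonicity, $(y-\bar y)\cdot(\bar y-x)\ge0$. Hence $y=\bar y$, contrary to Corollary \ref{inj}.

Take $(\bar x,\bar y)$ as base point, and suppose $\nu\cdot e^*\le0$. Since $\F$ is $C^{1,1/2}$, the point $X=-se^*+Cs^{3/2}\nu$ lies in $U-\bar x$ for a suitable $C$ and all small $s$. As $Y\cdot e^*\ge0$, \eqref{Heta} gives $\psi\le Cs^{3/2}|Y|\le Cs^{9/4}$. This contradicts the lower bound in \eqref{Heta}.
\end{proof}

We decrease $r_0$ so that $\Gamma_0$ projects into $\Om\setminus\blm$ and onto $\blm\cap B_{r_0}(\bar y)$, and so that $a^*>0$ on the latter set. We use only base points with $x_0\in\F$. The equation $A=0$ of $\F$ then reads
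\begin{equation}\label{FB}
|y_0-x_0|\,X\cdot\nu(x_0)=\tfrac12|X|^2-u(X).
\end{equation}

\begin{proposition}\label{tang}
If $f,g$ are Dini continuous, then $|Y\cdot\tau|\le C\sqrt\psi$ on $\Gamma_0$ for every unit vector $\tau\perp\nu(x_0)$.
\end{proposition}

\begin{proof}
Now $u,v$ are $C^2$ in the interior. Write $\phi=Y\cdot\tau$, $\rho=\rho_\tau(t)$, $\m=\m(t)$ and $I=I_\tau(t)\approx\rho^2\m$. Let
\[
\vartheta=\D(c_1^{-3}t)+\eps(t).
\]
By \eqref{sum}, $\int_0\vartheta\,dt/t<\infty$ with a uniform bound, and $\m\approx t^{n/2}$. It suffices to prove
\begin{equation}\label{goal}
t\frac d{dt}\log\big(t^{-n/2-1}I\big)\ge-C\vartheta.
\end{equation}
Indeed, integration then gives $I\le Ct^{n/2+1}$, so that $\rho^2\le Ct$.

Let $\zeta=v-u$. Its gradients in the variables $x$ and $y$ are $D_x\zeta=HX-Y$ and $D_y\zeta=X-H^{-1}Y$. Write $\p_\tau=\tau\cdot D_x$, $\zeta_\tau=\p_\tau\zeta$ and $H_{\tau\tau}=H\tau\cdot\tau$. Then
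\[
\p_\tau u=\phi,\quad\p_\tau\phi=H_{\tau\tau},\quad\p_\tau v=\phi+\zeta_\tau,\quad\zeta_\tau^2\le H_{\tau\tau}E,\quad HD_y\zeta\cdot D_y\zeta=E.
\]
Besides $G$ we use the weights $G_1=e^{-2v/t}$ and $G_2=e^{-2c_1u/t}$. By \eqref{abc}, $G,G_1\le G_2\le e^{-2c_1^2\psi/t}$. So by \eqref{poly},
\begin{equation}\label{EG}
\int(\rho^2+\phi^2)EG_2\le Ct\vartheta I.
\end{equation}

\emph{Step 1: integration by parts in the direction $\tau$.} On $\F$, the normal $\nn$ is parallel to $y-x=(y_0-x_0)+Y-X$. Hence $|\nn\cdot\tau|\le C(|X|+|Y|)\le C\psi^{\frac12-\eta}$. Let $\Phi$ be a continuous $W^{1,1}$ function with $|\Phi|\le Ce^{-c\psi/t}$. By Lemma \ref{bdry} and \eqref{width} with $\eta=1/12$,
\begin{equation}\label{ibp}
t\Big|\int_U\p_\tau\Phi\,dx\Big|=t\Big|\int_{\p U}\Phi\,\nn\cdot\tau\Big|\le Ct^{1-2\eta}\m\le Ct^{1/4}\rho\m\le C\eps\rho\m.
\end{equation}
Taking $\Phi=\phi G_2/\rho$ gives $t\int H_{\tau\tau}G_2\le CI$. By \eqref{EG} and Cauchy--Schwarz,
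\begin{equation}\label{first}
\int(\rho+|\phi|)|\zeta_\tau|G_2\le C\sqrt\vartheta\,I.
\end{equation}

\emph{Step 2: the Brascamp--Lieb inequality.} Taking $\Phi=G_1$ in \eqref{ibp} gives $\int(\phi+\zeta_\tau)G_1=O(\eps\rho\m)$. So $|\int\phi G_1|\le C\sqrt\vartheta\rho\m$ by \eqref{first}. Taking $\Phi=\phi G_1/\rho$ gives
\[
\frac t2\int H_{\tau\tau}G_1=\int\phi^2G_1+\int\phi\zeta_\tau G_1+O(\eps I).
\]
On the other hand, apply \eqref{BL} on the convex set $\Lm\cap B_{r_0}(\bar y)$ with the potential $2v/t$. Since $D_y\phi=\tau$ and $(D^2v)^{-1}=H$,
\[
\int\phi^2G_1\le\frac t2\int H_{\tau\tau}G_1+\frac{(\int\phi G_1)^2}{\int G_1}+C\eps I\le\frac t2\int H_{\tau\tau}G_1+C\vartheta I.
\]
Comparing the last two displays, we obtain the one-sided bound
\begin{equation}\label{sign}
\int\phi\zeta_\tau G_1\ge-C\vartheta I.
\end{equation}
This improves $\sqrt\vartheta$ in \eqref{first} to $\vartheta$.

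\emph{Step 3: change of weight.} Let $\bar\zeta$ be the mean of $\zeta$ with respect to $e^{-c_1^2v/t}dy$, and put $\xi=(\zeta-\bar\zeta)/t$. Since $|\zeta|\le\psi$, we have $|\bar\zeta|\le Ct$ and $|\xi|\le C(1+\psi/t)$. By \eqref{poly} and a second application of \eqref{BL},
\[
\int\phi^2\xi^2G_2\le C\rho^2\int\xi^2e^{-c_1^2v/t}\le\frac{C\rho^2}t\int Ee^{-c_1^2v/t}\le C\vartheta I.
\]
Let $J=t\int H_{\tau\tau}\xi^2G_2$ and $R=\int|\phi\xi\zeta_\tau|G_2$. By \eqref{EG}, $R\le C(J\vartheta I)^{1/2}$. Moreover,
\[
t\,\p_\tau(\phi\xi^2G_2)=\big(tH_{\tau\tau}\xi^2+2\phi\xi\zeta_\tau-2c_1\phi^2\xi^2\big)G_2,
\]
so \eqref{ibp} gives $J\le CR+C\vartheta I$. Hence $J\le C\vartheta I$ and $R\le C\vartheta I$.

Now $e^{-\bar\zeta/t}G=e^\xi G_1$, and so
\[
|e^{-\bar\zeta/t}G-G_1|\le|\xi|\max\{G_1,e^{-\bar\zeta/t}G\}\le C|\xi|G_2.
\]
Together with \eqref{sign} and the bound for $R$, this yields
\begin{equation}\label{sign2}
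\int\phi\zeta_\tau G\ge-C\vartheta I.
\end{equation}

\emph{Step 4: conclusion.} Apply the divergence theorem on $U$ to $\phi^2G\,X$. Since $X\cdot D_x\phi=\phi+\zeta_\tau$,
\[
\int\Big(n+2-\frac{\psi+p}t\Big)\phi^2G+2\int\phi\zeta_\tau G=f(x_0)\int_{\p U}\phi^2j^+G+O(\eps I).
\]
Add \eqref{yside} with $e=\tau$. The boundary integrals are $O(\vartheta I)$, and so is $t^{-1}\int\phi^2EG$. Therefore
\[
4tI'-(2n+4)I=2\int\phi\zeta_\tau G+O(\vartheta I).
\]
By \eqref{sign2}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} $ii)$]
Let $x\in\F$ be close to $x_0$, and let $X',Y'$ be the components of $X,Y$ orthogonal to $\nu(x_0)$. By Proposition \ref{tang} and \eqref{FB},
\[
\psi=X\cdot Y\le C|X|\sqrt\psi+C(|X|^2+\psi)|Y|.
\]
As $|Y|$ is small, $\psi\le C|X|^2$, and hence $|Y'|\le C|X|$. The component of $\nu(x)$ orthogonal to $\nu(x_0)$ is $(Y'-X')/|y-x|$. So $|\nu(x)-\nu(x_0)|\le C|x-x_0|$, uniformly in the base point.
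\end{proof}

\subsection{$C^{2,\alpha}$ regularity}\label{s44}

Assume that $f,g\in C^\alpha$ and that $\p\Lm$ is $C^{1,\alpha}$ near $\bar y$. We use the reflection argument of \cite[\S5]{CLW1} and the iteration of \cite{JW}.

By Lemma \ref{obl}, we may decrease $r_0$ and change variables by $X\mapsto MX$, $Y\mapsto M^{-T}Y$, with $M$ and $M^{-1}$ bounded, so that both inner normals at the base point are $e_n$ and $\det D^2u\to1$ as $X\to0$. We identify $U$ and $\F$ with their images in the new variables. Then
\[
u_n\ge0\ \text{ in }\R^n,\qquad|X_n|\le C|X|^2\ \text{ and }\ u_n\le C|Du|^{1+\alpha}\ \text{ on }\F.
\]
Since $u_n\ge0$ and $u$ is convex, the upper bound for $u$ in \eqref{Heta} and the corresponding gradient bound hold in a full neighbourhood of $0$.

\begin{lemma}\label{iter}
Let $\eta\ge0$ be small, and suppose that \eqref{Heta} holds at all base points on $\F$. Then there is a positive definite quadratic form $\Pi$, with bounded coefficients and $\det D^2\Pi=1$, such that
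\[
|u-\Pi|\le C|X|^{2+\alpha-C\eta}\quad\text{in }\overline U\text{ near }0.
\]
\end{lemma}

\begin{proof}
Write $O^*(h^k)$ for a quantity bounded by $Ch^{k-C\eta}$. For small $h$, choose $r=Ch^{\frac12-\eta}$ so that $u\ge2h$ on $\overline U\cap\p B_r$. Choose $s=Cr^2$ so that $\overline B_r\cap\{X_n\ge s\}\subset U$. The function
\[
\tilde u_h(X)=u(X_1,\dots,X_{n-1},s+|X_n-s|)
\]
is convex, because $u_n\ge0$. Let $D_h=\{\tilde u_h<h\}$ and $D_h^+=D_h\cap\{X_n>s\}$. Since $u(se_n)=o(h)$, convexity gives $D_h^+\subset U\cap B_r$. Let $w_h$ be the convex solution of
\[
\det D^2w_h=1\ \text{ in }D_h,\qquad w_h=h\ \text{ on }\p D_h.
\]
It is smooth in $D_h$ and even about $\{X_n=s\}$, and $|w_h-h|\le Cr^2$.

Each point of $D_h\cap\{X_n=s\}$ is within $Cs$ of $\F$, so there $u_n\le Cr^{(1-\eta)(1+\alpha)}+Cs^{1-\eta}$. Hence there is $\theta=O^*(h^{\alpha/2})$ such that
\[
0\le u_n<\theta\sqrt h\ \text{ on }D_h\cap\{X_n=s\},\qquad|(\det D^2u)^{1/n}-1|<\theta\ \text{ in }D_h^+.
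\]
Consider the barriers
\[
w^\pm=h+(1\mp\theta)(w_h-h)\pm\theta\sqrt h\,(r-X_n).
\]
The function $\pm(u-w^\pm)$ is nonpositive on the curved part of $\p D_h^+$. It has no interior maximum, by comparison of the determinants. It has no maximum on the flat part, where its $X_n$-derivative is positive. Thus $w^-\le u\le w^+$ in $D_h^+$, and
\[
\tilde u_h-w_h=O^*(h^{1+\alpha/2})\quad\text{in }D_h.
\]
By the gradient bound, $\tilde u_h-u=O^*(h^{3/2})$ in $\overline U\cap B_r$, and $\tilde u_h-\tilde u_{h/4}=O^*(h^{3/2})$ in $B_{2r}$.

In particular, $w_h(0)$ and $\min w_h$ are $o(h)$, so $|D_h|\approx h^{n/2}$. As $D_h\subset B_{2r}$, all axes of the John ellipsoid of $D_h$ lie between $ch^{\frac12+C\eta}$ and $Ch^{\frac12-\eta}$. Also $D_{h/4}\subset D_h$ and $\{w_h<h/16\}\subset\{w_{h/4}<h/8\}$. Normalise $D_h$ by an affine map and divide the functions by $h$. By Pogorelov's and the higher interior estimates \cite{Fb}, both $w_h$ and $w_{h/4}$ are then uniformly convex, with bounded $C^4$ norm, on $\{w_h<h/16\}$. So their difference solves a uniformly elliptic linear equation with $C^2$ coefficients there. Applying the Schauder estimates and scaling back, we get
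\[
D^i(w_h-w_{h/4})=O^*(h^{(2+\alpha-i)/2})\quad\text{in }B_{ch^{1/2+C\eta}},\qquad 0\le i\le3.
\]

Take $h_k=4^{-k}h_0$, and let $\Pi_k$ be the second order Taylor polynomial of $w_{h_k}$ at $0$. Summing the last estimate, we see that $\Pi_k$ converges to a convex polynomial $\Pi$ with bounded coefficients and $\det D^2\Pi=1$. Moreover, in the ball of radius $ch_k^{\frac12+C\eta}$,
\[
D^3w_{h_k}=O^*(h_k^{(\alpha-1)/2}),\qquad\Pi-\Pi_k=O^*(h_k^{1+\alpha/2}).
\]
Hence $u-\Pi=O^*(h_k^{1+\alpha/2})$ in the intersection of this ball with $\overline U$, which is the required estimate. By \eqref{Heta}, $\Pi(0)=0$ and $D\Pi(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} $iii)$]
Lemma \ref{iter} with a small $\eta>0$ gives $u\approx|X|^2$ in $\overline U$. So \eqref{Heta} holds with $\eta=0$, at all base points of $\F$ near $\bar x$. A second application of the lemma gives $|u-\Pi|\le C|X|^{2+\alpha}$.

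Let $x\in U$ be at a small distance $d$ from $\F$, and take its nearest point on $\F$ as base point. Apply the interior $C^{2,\alpha}$ estimate to $u$, rescaled to $B_{d/2}(x)$, and then the Schauder estimate to $u-\Pi$. This gives $|D^2u-D^2\Pi|\le Cd^\alpha$ and $[D^2u]_{C^\alpha}\le C$ in $B_{d/4}(x)$. Hence $u$, and therefore $A$, is $C^{2,\alpha}$ in $U$ up to $\F$. Since $A=0$ and $DA\ne0$ on $\F$, the free boundary is $C^{2,\alpha}$.

As $D^2u>0$, the function $A^*$ is also $C^{2,\alpha}$ in $\blm$ near $\bar y$. We have $DA^*(y)=x-y$, and $a(x)=0$ when $y\in\p\Lm$. So
\[
\det(\mathrm{Id}+D^2A^*)=\frac{g(y)}{f(y+DA^*)}\ \text{ in }\Lm,\qquad A^*+\tfrac12|DA^*|^2=\lambda\ \text{ on }\p\Lm.
\]
By Lemma \ref{obl}, the boundary condition is oblique. If $f,g$ and $\p\Lm$ are smooth, then $A^*$ is smooth up to $\p\Lm$ by the Schauder theory \cite[Theorem 11.1]{ADN}. Hence $\F$, which is locally $T^{-1}(\p\Lm)$, is smooth.
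\end{proof}

\section{Examples}\label{S5}

Throughout this section $n=2$ and $\bom\cap\blm=\emptyset$. The obstruction in the next lemma is known for the complete transport between convex domains \cite{CT,CFT}. We need it in the following form, and also with source and target exchanged.

\begin{lemma}\label{rigid}
Let $f=g=1$ and $(x_0,y_0)\in\Gamma$. Suppose that $U$ has a corner of angle in $(0,\pi)$ at $x_0$, and that $\p V$ has a tangent line at $y_0$. Then $\psi/|X|^2$ is unbounded on $\p U$ near $x_0$.
\end{lemma}

\begin{proof}
Suppose it is bounded. Consider the triangle spanned by $x_0$ and two points at distance $s$ on the two sides of the corner. By convexity $u\le Cs^2$ on it, and it contains $x_0+cs(\mathcal B-x_0)$. So the first inequality in \eqref{ray} gives $|Y|\le C\sqrt\psi$. Also, the convex set which corresponds on the source side to $\W_t$ contains a disc of radius $c\sqrt t$ and has area at most $Ct$. So its diameter is at most $C\sqrt t$, and $|X|\le C\sqrt\psi$. Thus $\psi\approx|X|^2\approx|Y|^2$.

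By \eqref{sum}, there are $s_k\to0$ with $\D(s_k^2)\to0$. A subsequence of $s_k^{-2}v(s_kY)$ converges in the open tangent half-plane to a solution $v_\infty$ of $\det D^2v_\infty=1$. In the plane such solutions are strictly convex, so the convergence is locally smooth. Hence $E=0$ in the limit, that is, $D^2v_\infty\,Y=Dv_\infty$.

Differentiating, we get $D^3v_\infty(Y,\cdot,\cdot)=0$. By the equation, $D^3v_\infty$ is also trace-free with respect to $D^2v_\infty$. In dimension two these two facts force $D^3v_\infty=0$. So $Dv_\infty$ is an invertible linear map which sends a half-plane into a closed sector of angle less than $\pi$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3} $i)$]
Since $0<m<|\Om|$ and $\Om$ is connected, $\F\neq\emptyset$. Suppose that an open arc $\F'\subset\F$ is $C^2$. By \eqref{FB}, there is a continuous function $k\ge0$ on $\F'$ such that, for each base point $x_0\in\F'$,
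\[
u(X)=(k(x_0)+o(1))|X|^2\quad\text{along }\F.
\]
If $k(x_0)>0$, then $c|X|^2\le\psi\le|X||Y|$ on $\F$, so $\psi\le C|Y|^2$ on $\p\Lm$ near $y_0$. By Lemma \ref{rigid}, $y_0$ is not a corner. Since $T$ maps $\F'$ homeomorphically onto an open arc of $\p\Lm$, the function $k$ vanishes on a dense set, and hence identically.

So $\psi=o(|X|^2)$ along $\F'$ at every base point, and Proposition \ref{tang} gives $Y\cdot\tau=o(|X|)$. By Lemma \ref{obl}, $\p\Lm$ is a Lipschitz graph in the direction $\nu(x_0)$ near $y_0$, so $|Y|\le C|Y\cdot\tau|$. Thus $T$ has zero derivative along $\F'$, contrary to its injectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3} $ii)$]
Since $g_m=g$, we may add $1$ to both $a^*$ and $\lambda$, so that $V=\Lm$. On $\bom$, the function $A$ increases strictly in the direction joining the centres of the discs, and it changes sign. So $A(x_0)=0$ for some $x_0\in\p\Om$.

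By Lemma \ref{trans}, $\nu(x_0)$ is not the outer normal of $\Om$. It is not the inner normal either, since then $\Om\subset\{P_{y_0}>0\}$ and $m=|\Om|$. Hence $U$ has a corner at $x_0$, formed by an arc of $\F$ and an arc of $\p\Om$.

Suppose $\F$ is $C^{1,1}$ up to $x_0$. The identity \eqref{FB} still holds at $x_0$, so $\psi\le C|X|^2$ on $\F$. Let $\tau$ and $\tau^*$ be unit tangents of $\F$ at $x_0$ and of $\p\Lm$ at $y_0$. If $\tau\cdot\tau^*=0$, then on $\F$
\[
\psi\le C|X||Y|(|X|+|Y|)\le C\psi^{\frac32-3\eta},
\]
which is impossible. So $\tau\cdot\tau^*\ne0$. Given a point $\tilde X$ on the other side of the corner, choose $X$ on $\F$ with $\psi=\tilde\psi$. By \eqref{abc},
\[
|X||\tilde Y|\le C|X\cdot\tilde Y|\le C\tilde\psi\le C|\tilde X||\tilde Y|.
\]
Therefore $\tilde\psi\le C|X|^2\le C|\tilde X|^2$, contrary to Lemma \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3} $iii)$]
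Let $\Om=(-1,1)^2$, $\Lm=(-1,1)\times(2,3)$ and $Y=y-2e_2$. Put
\[
\ell(r)=1+\kappa\chi(r)\log\log(1/r),
\]
where $0\le\chi\le1$ is smooth, equals $1$ near $0$, and vanishes for $r\ge r_1$. If $r_1$ and then $\kappa$ are small, the quantity $\epsilon(r)=r\ell^3+\ell\sum_{i=1}^3r^i|\ell^{(i)}|$ is small on $(0,r_1]$ and tends to $0$ as $r\to0$. With $\ell=\ell(|Y|)$, define
\[
w=\tfrac12\big(\ell^{-1}Y_1^2+\ell Y_2^2\big),\qquad R=2-\sqrt{4+2(Y\cdot Dw-w)-|Dw|^2},\qquad v=w+Y_2R.
\]
Then $v=|Y|^2/2$ for $|Y|\ge r_1$. For $|Y|<r_1$ we have $|D^iR|\le C\ell^2|Y|^{2-i}$, $i\le2$, and so
\[
D^2v=\operatorname{diag}(\ell^{-1},\ell)+O(\epsilon/\ell).
\]
Hence $v$ is $C^1$ and strictly convex on $\blm$, and $g:=\det D^2v=1+O(\epsilon)$ is positive and continuous on $\blm$. The map $Dv$ sends $\Lm$ onto the part $U$ of $\Om$ lying above the graph
\[
\F=\{(\p_1w,R)(Y_1,0):\ |Y_1|<1\}.
\]

Let $u$ be the Legendre transform of $v$ in the variable $Y$. Set $a=u+2x_2-|x|^2/2$ in $\overline U$, $a=0$ below $\F$, and $a^*=v-|y|^2/2+\lambda$, with $\lambda$ so large that $a^*>0$. The choice of $R$ gives $a=0$ on $\F$. Since $\p_2a=y_2-x_2>0$, we have $a>0$ in $U$. For $x\in\overline U$,
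\[
a(x)+a^*(y)+\cc(x,y)-\lambda=u(x)+v(Y)-x\cdot Y\ge0,
\]
with equality when $x=Dv(Y)$. The inequality persists below $\F$, because $\cc(x,y)$ increases as $x_2$ decreases. So \eqref{dual} holds with $f=1$ and $m=\int g$, and $\F$ is the free boundary.

Along $\F$, as $Y_1\to0$, we have $x_1=(1+o(1))Y_1/\ell$ and $x_2=-(1+o(1))Y_1^2/(4\ell)$. Thus $x_2=-(1+o(1))\ell x_1^2/4$. Since $\ell\to\infty$, the curve $\F$ is not $C^{1,1}$ at the origin.
\end{proof}

\end{document}
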